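\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}
\newcommand{\topic}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}

\title[Planar fat minors and asymptotic dimension]{Graphs excluding a planar fat minor\\ have asymptotic dimension at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Georgakopoulos and Papasoglu conjectured that graphs that exclude a grid as a fat minor have \emph{asymptotic dimension} at most~$1$. This means that, for every~$r$, their vertices can be $2$-coloured so that steps of length at most~$r$ within one colour never lead far from the starting point. We prove this conjecture, with a bound that is linear in~$r$.
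\end{abstract}

\maketitle

\section{Introduction}

By the Grid Minor Theorem of Robertson and Seymour~\cite{RS}, a minor-closed class of graphs has bounded treewidth exactly when it omits a planar graph. The same dividing line appears in large-scale geometry, through Gromov's notion of asymptotic dimension~\cite{Gromov}. A class of graphs has \emph{asymptotic dimension} at most~$n$ if there is a function~$f$ with the following property. For every positive integer~$r$, each graph in the class has a vertex colouring with $n+1$ colours in which every monochromatic sequence of vertices with consecutive distances at most~$r$ has its ends at distance at most~$f(r)$. If $f$ can be taken to be linear, then the class has \emph{Assouad--Nagata dimension} at most~$n$. Bonamy et al.~\cite{BBE} proved that classes of bounded treewidth have asymptotic dimension at most~$1$, whereas grids have asymptotic dimension~$2$. So a minor-closed class has asymptotic dimension at most~$1$ exactly when it omits a planar graph.

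Asymptotic dimension is invariant under quasi-isometries, but the property of excluding a minor is not. Coarse graph theory therefore works with \emph{$K$-fat minors}, which are minors whose branch sets and connecting paths are at distance at least~$K$ from each other unless they are required to meet (see Section~\ref{sec:prelims}). Bonamy et al.~\cite{BBE} asked whether excluding a fat minor bounds the asymptotic dimension. For grids, Georgakopoulos and Papasoglu~\cite{GP} proposed the following sharp answer; see also the discussion in~\cite{AD}. Since every planar graph is a minor of a grid, we state it for planar graphs.

\begin{conjecture}\label{conj:main}
For every finite planar graph~$H$ and every positive integer~$K$, the graphs with no $K$-fat $H$ minor have asymptotic dimension at most~$1$.
\end{conjecture}

This would have followed from their \emph{coarse grid conjecture}, according to which such graphs are quasi-isometric to graphs of bounded treewidth. However, Albrechtsen and Davies~\cite{AD} disproved the coarse grid conjecture, leaving Conjecture~\ref{conj:main} open.

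Conjecture~\ref{conj:main} is known for those~$H$ for which a quasi-isometry to a graph of bounded treewidth has been found. These include forests~\cite{NSS}, $K_{2,3}$~\cite{FP}, $K_4$~\cite{AJKW}, and $K_{2,t}$~\cite{ADG}. For arbitrary~$H$, Hickingbotham~\cite{Hick} obtained the bound~$2$ for classes that are also hereditary and have bounded maximum degree. Without such assumptions, we know of no earlier finite bound when $H$ is a large grid.

\smallskip
We prove Conjecture~\ref{conj:main} in full, and for the larger of the two dimensions.

\begin{theorem}\label{thm:main}
For every finite planar graph~$H$ and every positive integer~$K$, the class of finite and infinite graphs with no $K$-fat $H$ minor has Assouad--Nagata dimension at most~$1$.
\end{theorem}

For $r\geq K$, the linear bound does not even depend on~$K$; see Theorem~\ref{thm:uniform}.

\topic{Geometric implications}
The infinite grid has asymptotic dimension~$2$ and no non-planar minor, so Theorem~\ref{thm:main} gives a characterisation of planarity.

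\begin{corollary}
Let $H$ be a finite graph and let $K$ be a positive integer. The graphs with no $K$-fat $H$ minor have asymptotic dimension at most~$1$ if and only if $H$ is planar.
\end{corollary}

In particular, every graph of asymptotic dimension at least~$2$ contains every finite planar graph as a $K$-fat minor for every~$K$. A $2$-fat minor is also an induced minor, as one sees by adding the interior of each connecting path to one of its two branch sets. Hence excluding a planar induced minor also forces Assouad--Nagata dimension at most~$1$.

\topic{Related work}
Our proof adapts the idea with which Chudnovsky, Gollin, Krnc, and Milani\v{c}~\cite{CGKM} found dominated balanced separators in wheel-induced-minor-free graphs. They begin with a large separator built around a cycle, and single out the heavy component of the graph without the cycle. They then thin the separator out to the part near the attachments of that component. There are few attachments, as otherwise the component would be the hub of a large wheel.

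We also thin out separators built around connected sets, with the component that contains a fixed root playing the role of the heavy component. One hub is not enough to force a grid, so we iterate. Each round provides every remaining part of the separator with a further hub, and a set with many hubs is covered by few balls.

The other ingredients have the following origins. Lemma~\ref{lem:manycolours} is a version of the iterated layering of Klein, Plotkin, and Rao~\cite{KPR}, which Ostrovskii and Rosenthal~\cite{OR} applied to asymptotic dimension. Observation~\ref{obs:scattered}\ref{it:union} is the argument behind the finite union theorem of Bell and Dranishnikov~\cite{BD}. The final passage from separators to a $2$-colouring follows the usual comparison of inductive and covering dimension; see~\cite{DZ} for its asymptotic form.

For non-planar~$H$, Bonnet, Le, Pilipczuk, and Pilipczuk~\cite{BLPP} proved a coarse separator theorem for graphs with no fat $H$ minor. We do not answer the question of Bonamy et al.\ for such~$H$.

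\topic{Structure of the paper}
Section~\ref{sec:prelims} fixes the notation. In Section~\ref{sec:main} we develop the thinning argument, state the main lemma about sets with many hubs, and deduce the theorem from it. Section~\ref{sec:meshes} introduces meshes and uses them to prove the main lemma.

\section{Preliminaries}\label{sec:prelims}

\topic{Basic notions and notation}
We write $[k]=\{1,\dots,k\}$. All numerical parameters are integers, and they are positive unless stated otherwise, except that radii and diameter bounds may be~$0$. The host graph~$G$ may be infinite, while graphs called $H$ or~$\Gamma$ are finite.

We denote distance in~$G$ by~$d$. The distance between two sets is infinite if no path joins them. Distances and diameters are measured in~$G$ unless stated otherwise. For $X\subseteq V(G)$, let
\[
N^t[X]=\{v\in V(G): d(v,X)\leq t\},\qquad N[X]=N^1[X],\qquad N(X)=N[X]\setminus X.
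\]
A \emph{ball} of radius~$t$ is a set $N^t[\{v\}]$. Every path from $X$ to its complement meets $N(X)$, and for all sets $X$ and~$Y$ we have
\begin{equation}\label{eq:boundary}
N(X\cup Y)\subseteq (N(X)\setminus Y)\cup N(Y).
\end{equation}
A set~$X$ is \emph{connected} if it is non-empty and $G[X]$ is connected. The \emph{components} of~$X$ are the vertex sets of the components of~$G[X]$. We identify paths with their vertex sets.

\topic{Scattered sets}
An \emph{$r$-path} in~$X$ is a finite sequence of vertices of~$X$ in which consecutive vertices are at distance at most~$r$. The \emph{$r$-components} of~$X$ are the classes of the relation of being joined by an $r$-path in~$X$. We call $X$ \emph{$(r,\Delta)$-scattered} if all its $r$-components have diameter at most~$\Delta$. This property survives passing to a subset, decreasing~$r$, and increasing~$\Delta$.

\begin{observation}\label{obs:scattered}
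Let $X,Y\subseteq V(G)$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item\label{it:balls} If $X$ is covered by $k$ balls of radius~$\rho$, then $X$ is $(r,k(2\rho+r))$-scattered.
\item\label{it:nbhd} If $X$ is $(r+2w,\Delta)$-scattered, then $N^w[X]$ is $(r,\Delta+2w)$-scattered.
\item\label{it:union} If $X$ is $(r,\Delta)$-scattered and $Y$ is $(\Delta+2r,\Delta')$-scattered, then $X\cup Y$ is $(r,\Delta'+2\Delta+2r)$-scattered.
\end{enumerate}
\end{observation}

\begin{proof}
For~\ref{it:balls}, replace each vertex of an $r$-path in~$X$ by the centre of a ball containing it. This gives a $(2\rho+r)$-path, which we can shorten to one with the same ends and at most $k$ terms. For~\ref{it:nbhd}, replace each vertex of an $r$-path in $N^w[X]$ by a nearest vertex of~$X$, which gives an $(r+2w)$-path in~$X$.

For~\ref{it:union}, consider an $r$-path in $X\cup Y$, which we may assume meets~$Y$. Its terms in~$Y$ form a $(\Delta+2r)$-path, so the first and the last of them are at distance at most~$\Delta'$. These two terms are within distance $\Delta+r$ of the respective ends of the $r$-path.
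\end{proof}

\topic{Fat minors}
A \emph{model} of~$H$ in~$G$ consists of a connected \emph{branch set}~$U_x$ for each vertex~$x$ of~$H$, and a \emph{branch path}~$E_{xy}$ for each edge~$xy$ of~$H$. The path $E_{xy}$ has one end in~$U_x$, the other end in~$U_y$, and no internal vertex in $U_x\cup U_y$. The model is \emph{$K$-fat} if any two of these sets and paths are at distance at least~$K$, except for pairs of the form $U_x,E_{xy}$. If there is such a model, then $H$ is a \emph{$K$-fat minor} of~$G$.

\begin{observation}\label{obs:minor}
If $\Gamma$ is a $K$-fat minor of~$G$, then so is every minor~$H$ of~$\Gamma$.
\end{observation}

\begin{proof}
Choose disjoint connected sets $X_v\subseteq V(\Gamma)$ for $v\in V(H)$, and an edge of~$\Gamma$ between $X_v$ and~$X_w$ for each $vw\in E(H)$. Represent $v$ by the union of the branch sets and branch paths of $\Gamma[X_v]$, and represent $vw$ by the branch path of the chosen edge. All required distances are inherited from the model of~$\Gamma$.
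\end{proof}

\topic{Balanced separators}
For $W\subseteq V(\Gamma)$, a set $S\subseteq V(\Gamma)$ is a \emph{balanced separator for~$W$} if each component of $\Gamma-S$ contains at most $|W|/2$ vertices of~$W$. A graph of treewidth less than~$t$ has a balanced separator of size at most~$t$ for every~$W$, see \cite[Lemma~7.19]{CFK}. The Grid Minor Theorem therefore has the following consequence, which is the only external result in our proof.

\begin{theorem}[\cite{RS}]\label{thm:grid}
For every planar graph~$H$ there is a positive integer~$t_H$ such that every finite $H$-minor-free graph has a balanced separator of size at most~$t_H$ for each set of its vertices.
\end{theorem}

\section{The main theorem}\label{sec:main}

We say that a set $X\subseteq V(G)$ has \emph{$j$ hubs with parameters $(\sigma,D)$} if there are connected sets $R_1,\dots,R_j$ such that
\begin{itemize}
\item any two of the sets $X,R_1,\dots,R_j$ are at distance more than~$\sigma$, and
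\item $X\subseteq N^D[R_i]$ for every $i\in[j]$.
\end{itemize}
We allow $j=0$, in which case there is no condition. The graph~$G$ is \emph{$(k,\sigma,\lambda)$-narrow} if, whenever $\sigma\leq D\leq\lambda\sigma$, every set that has $k$ hubs with parameters $(\sigma,D)$ is covered by fewer than $k$ balls of radius~$3D$. Narrowness is the only property of~$G$ used in the next two subsections.

\subsection{Thinning out separators}

The first lemma provides our substitute for the heavy component.

\begin{lemma}\label{lem:root}
Let $M\subseteq V(G)$ and let $\mathcal C$ be a family of pairwise disjoint connected subsets of~$M$. There are sets $R_C\subseteq M\setminus C$ for $C\in\mathcal C$, each empty or connected, such that any two distinct $C,C'\in\mathcal C$ in the same component of~$M$ satisfy $C'\subseteq R_C$ or $C\subseteq R_{C'}$.
\end{lemma}

\begin{proof}
We treat each component of~$M$ separately, so assume that $M$ is connected, and fix a root $z\in M$. Let $R_C$ be the component of $M\setminus C$ that contains~$z$, or let $R_C=\emptyset$ if $z\in C$. Given distinct $C$ and~$C'$, assume by symmetry that in $G[M]$ the root is at least as close to~$C'$ as to~$C$. Since $C\cap C'=\emptyset$, a shortest path in $G[M]$ from $z$ to~$C'$ avoids~$C$. Hence $C'\subseteq R_C$.
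\end{proof}

We now show that in a narrow graph every set can be enlarged slightly so that its neighbourhood becomes scattered. Given~$k$, we define
\[
a_k=1,\quad b_k=9k,\qquad\text{and}\qquad a_j=22a_{j+1}^2,\quad b_j=3b_{j+1}^2\quad\text{for }0\leq j<k.
\]

\begin{lemma}\label{lem:thinning}
Let $G$ be $(k,\sigma,\lambda)$-narrow, let $0\leq j\leq k$, and let $r$ and~$D$ satisfy
\[
r\geq\sigma,\qquad D\geq a_jr,\qquad b_jD\leq\lambda\sigma.
\]
If $X\subseteq V(G)$ has $j$ hubs with parameters $(a_jr,D)$, then there is a set $X'\supseteq X$ such that $N[X']\subseteq N^{a_jr}[X]$ and $N(X')$ is $(r,b_jD)$-scattered.
\end{lemma}

\begin{proof}
We use downward induction on~$j$. If $j=k$, then by narrowness $N[X]$ is covered by fewer than $k$ balls of radius $3D+1\leq 4D$. As $r\leq D$, Observation~\ref{obs:scattered}\ref{it:balls} shows that we can take $X'=X$.

Now let $j<k$, and set
\[
a=a_{j+1},\qquad b=b_{j+1},\qquad s=2ar,\qquad v=as.
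\]
Thus $a_jr=11v\leq D$ and $b_j=3b^2$. Let $M=N^{10v}[X]$. We refer to the given hubs of~$X$ as the \emph{old hubs}, and note that
\begin{equation}\label{eq:old}
v<d(x,R)\leq 2D\qquad\text{for every $x\in M$ and every old hub $R$.}
\end{equation}
Let $\mathcal C$ be the family of components of $N^{6v}[X]$, and let the sets~$R_C$ be given by Lemma~\ref{lem:root} for $M$ and~$\mathcal C$. For $C\in\mathcal C$, define
\[
A_C=N^v[C]\setminus N^{6v}[R_C].
\]
Observe that $N^{2v}[A_C]\subseteq N^{9v}[X]\subseteq M$.

\begin{claim}\label{clm:apart}
The sets~$A_C$ cover~$X$, and any two of them are at distance more than~$5v$.
\end{claim}

\begin{subproof}
Let $x\in X$ and let $C\in\mathcal C$ contain~$x$. The ball of radius~$6v$ around~$x$ lies in~$C$, and so it avoids~$R_C$. Hence $x\in A_C$.

Let $C,C'\in\mathcal C$ be distinct. If $d(C,C')>8v$, then $d(A_C,A_{C'})>6v$. Otherwise, a shortest path between $C$ and~$C'$ lies in $N^{4v}[C\cup C']\subseteq M$, so by symmetry we may assume that $C'\subseteq R_C$. Then $A_{C'}\subseteq N^v[R_C]$, while $d(A_C,R_C)>6v$.
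\end{subproof}

We thin out each separator $N(A_C)$ in two steps. The first step uses $C$ as a new hub, and the second uses~$R_C$.

\begin{claim}\label{clm:twosteps}
For every $C\in\mathcal C$ there is a set $A'_C\supseteq A_C$ such that $N[A'_C]\subseteq N^{2v}[A_C]$ and $N(A'_C)$ is $(r,3b^2D)$-scattered.
\end{claim}

\begin{subproof}
Partition $N(A_C)$ into
\[
F=N(A_C)\setminus N^v[C]\qquad\text{and}\qquad J=N(A_C)\cap N^v[C].
\]
Every vertex of~$F$ is at distance exactly $v+1$ from~$C$. Since $J$ is disjoint from~$A_C$, we have $J\subseteq N^{6v}[R_C]$.

Both $F$ and~$C$ lie in~$M$. By~\eqref{eq:old}, the old hubs together with~$C$ are therefore $j+1$ hubs of~$F$ with parameters $(v,2D)=(as,2D)$. We apply the induction hypothesis with $s$ and~$2D$ in place of $r$ and~$D$, which is allowed since $s\geq\sigma$, $2D\geq as$, and $2bD\leq\lambda\sigma$. We obtain a set $F'\supseteq F$ such that $N[F']\subseteq N^v[F]$ and $N(F')$ is $(s,2bD)$-scattered. By~\eqref{eq:boundary},
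\begin{equation}\label{eq:first}
N(A_C\cup F')\subseteq J\cup N(F').
\end{equation}

Let $E$ be the union of~$J$ and all $s$-components of $N(F')$ at distance at most~$s$ from~$J$. Then $E\subseteq N^{v+1}[A_C]\subseteq M$, and
\begin{equation}\label{eq:rest}
d(E,\,N(F')\setminus E)>s.
\end{equation}
We next find a set $E'\supseteq E$ such that $N[E']\subseteq N^{ar}[E]$ and $N(E')$ is $(r,3b^2D)$-scattered. If $J$ is empty, then so is~$E$, and we take $E'=\emptyset$. Otherwise $R_C$ is non-empty, and hence connected. We have
\[
d(E,R_C)>6v-(v+1)\geq ar.
\]
Moreover, every vertex of~$E$ is within distance $2bD+s$ of~$J$, and so within distance $2bD+s+6v\leq 3bD$ of~$R_C$. As $E$ and~$R_C$ lie in~$M$, it follows from~\eqref{eq:old} that the old hubs together with~$R_C$ are $j+1$ hubs of~$E$ with parameters $(ar,3bD)$. Since $3bD\geq ar$ and $b\cdot 3bD\leq\lambda\sigma$, the induction hypothesis with $r$ and~$3bD$ gives the desired set~$E'$.

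Let $A'_C=A_C\cup F'\cup E'$. Since $ar+1\leq v$, we have
\[
N[A'_C]\subseteq N^{v+1+ar}[A_C]\subseteq N^{2v}[A_C].
\]
By \eqref{eq:boundary} and~\eqref{eq:first},
\[
N(A'_C)\subseteq (N(F')\setminus E)\cup N(E').
\]
Both sets on the right are $(r,3b^2D)$-scattered. By~\eqref{eq:rest}, they are at distance more than $s-ar\geq r$ from each other, so their union is $(r,3b^2D)$-scattered too.
\end{subproof}

Let $X'$ be the union of the sets~$A'_C$. Then $X\subseteq X'$ and $N[X']\subseteq M\subseteq N^{a_jr}[X]$. The set $N(X')$ is contained in the union of the sets $N(A'_C)$. By Claims \ref{clm:apart} and~\ref{clm:twosteps}, these sets are $(r,b_jD)$-scattered and pairwise at distance more than $5v-4v\geq r$. Thus $N(X')$ is $(r,b_jD)$-scattered.
\end{proof}

\subsection{Hubs from layerings}

To make use of these separators, we need an initial cover of the graph by a bounded number of scattered sets. We obtain it from a second way of producing hubs.

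\begin{lemma}\label{lem:layering}
For every $s$ and every $X\subseteq V(G)$, there is a $2$-colouring of~$X$ such that each $2s$-component~$Y$ of a colour class satisfies one of the following:
\begin{itemize}
\item $Y$ has diameter at most~$4s$, or
\item there is a connected set $R\subseteq N^s[X]$ with $d(R,Y)>s$ and $Y\subseteq N^{4s}[R]$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $X$ has a single $2s$-component. Fix $z\in X$. The \emph{level} of a vertex of~$X$ is the least number of steps of a $2s$-path in~$X$ from~$z$ to that vertex. We colour each vertex by the parity of its level. Levels of vertices at distance at most~$2s$ differ by at most~$1$, so all vertices of~$Y$ have the same level~$\ell$. If $\ell\leq1$, then $Y$ has diameter at most~$4s$.

Otherwise, let $Q$ consist of the vertices of level at most $\ell-2$, and let $R=N^s[Q]$. Every vertex of~$Q$ is joined to~$z$ by a $2s$-path in~$Q$, so $R$ is connected. Finally, $d(Q,Y)>2s$ and $Y\subseteq N^{4s}[Q]$.
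\end{proof}

\begin{lemma}\label{lem:manycolours}
If $G$ is $(k,\sigma,\lambda)$-narrow and $\lambda\geq4k$, then $V(G)$ is the union of $2^k$ sets, each of which is $(\sigma,25k^2\sigma)$-scattered.
\end{lemma}

\begin{proof}
Let $s_j=(k+1-j)\sigma$ for $j\in[k]$, and let $\mathcal P_0=\{V(G)\}$. In round~$j$, apply Lemma~\ref{lem:layering} with~$s_j$ to each member of $\mathcal P_{j-1}$, and let $\mathcal P_j$ be the partition of $V(G)$ into all the resulting $2s_j$-components. Colour each vertex by the sequence of its $k$ colours.

Let $Y$ be a $\sigma$-component of one of these $2^k$ colour classes. Since $\sigma\leq2s_j$, induction on~$j$ shows that $Y$ lies in a single member~$X_j$ of~$\mathcal P_j$. Thus $V(G)=X_0\supseteq X_1\supseteq\dots\supseteq X_k\supseteq Y$. If some $X_j$ with $j\in[k]$ has diameter at most $4s_j\leq4k\sigma$, we are done.

Otherwise, for each $j\in[k]$ there is a connected set $R_j\subseteq N^{s_j}[X_{j-1}]$ with $d(R_j,X_j)>s_j$ and $X_j\subseteq N^{4s_j}[R_j]$. For $i<j$ we have $R_j\subseteq N^{s_j}[X_i]$, and so $d(R_i,R_j)>s_i-s_j\geq\sigma$. Hence $R_1,\dots,R_k$ are hubs of~$Y$ with parameters $(\sigma,4k\sigma)$, and $Y$ is covered by fewer than $k$ balls of radius $12k\sigma$. By Observation~\ref{obs:scattered}\ref{it:balls}, its diameter is at most $k(24k+1)\sigma\leq25k^2\sigma$.
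\end{proof}

\subsection{The main theorem}

The following statement implies Theorem~\ref{thm:main}, because for $r<K$ we can use the two sets obtained for $r=K$.

\begin{theorem}\label{thm:uniform}
For every planar graph~$H$ there is an integer~$c_H$ with the following property. If $r\geq K$ and $G$ has no $K$-fat $H$ minor, then $V(G)$ can be partitioned into two $(r,c_Hr)$-scattered sets.
\end{theorem}

The excluded minor enters only through the next lemma, whose proof is given in Section~\ref{sec:mainlemma}.

\begin{lemma}\label{lem:narrow}
Let $H$ be planar and let $k=4t_H$. If $G$ has no $K$-fat $H$ minor, then $G$ is $(k,10^4k^4\lambda^2s,\lambda)$-narrow for every~$\lambda$ and every $s\geq K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $k=4t_H$, $q=2^k$, and $\lambda=a_0b_0\geq4k$, and set
\[
c=10^4k^4\lambda^2\cdot\max\{\lambda,25k^2\}.
\]
For $s\geq K$, Lemma~\ref{lem:narrow} shows that $G$ is $(k,\sigma,\lambda)$-narrow with $\sigma=10^4k^4\lambda^2s\geq s$. We apply Lemma~\ref{lem:manycolours}, and also Lemma~\ref{lem:thinning} with $j=0$ and with $\sigma$ and $a_0\sigma$ in the roles of $r$ and~$D$. This gives the following two statements for every $s\geq K$.
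\begin{enumerate}[label=(\Alph*)]
\item\label{it:A} $V(G)$ is the union of $q$ sets that are $(s,cs)$-scattered.
\item\label{it:B} Every $X\subseteq V(G)$ is contained in a set $X'\subseteq N^{cs}[X]$ such that $N(X')$ is $(s,cs)$-scattered.
\end{enumerate}

For $i\in[q]$, let $s_i=6(c+3)^{i-1}r$, and let $w=cs_q$. By~\ref{it:A}, we can cover $V(G)$ by sets $X_1,\dots,X_q$ that are $(r+2w,c(r+2w))$-scattered. Let $X'_i$ be obtained from~$X_i$ by~\ref{it:B} with $s=s_i$, and let $S_i=N(X'_i)$. As $X'_i\subseteq N^w[X_i]$, Observation~\ref{obs:scattered}\ref{it:nbhd} shows that
\begin{equation}\label{eq:enlarged}
X'_i\text{ is }(r,\,c(r+2w)+2w)\text{-scattered.}
\end{equation}

Let $\Delta_0=0$ and $\Delta_i=(c+2)s_i$, so that $\Delta_{i-1}+6r\leq s_i$ for all $i\in[q]$. By induction on~$i$, the set $S_1\cup\dots\cup S_i$ is $(3r,\Delta_i)$-scattered. Indeed, $S_i$ is $(s_i,cs_i)$-scattered, so Observation~\ref{obs:scattered}\ref{it:union} gives the diameter bound $cs_i+2\Delta_{i-1}+6r\leq\Delta_i$.

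Let $S=S_1\cup\dots\cup S_q$. Colour the vertices of $N^r[S]$ red and all others blue. By Observation~\ref{obs:scattered}\ref{it:nbhd}, the red set is $(r,\Delta_q+2r)$-scattered. If $x\in X'_i$ is blue, then no path of length at most~$r$ from~$x$ meets $S_i=N(X'_i)$, so every vertex within distance~$r$ of~$x$ lies in~$X'_i$. Since the sets~$X'_i$ cover $V(G)$, each $r$-component of the blue set therefore lies in some~$X'_i$, and its diameter is bounded by~\eqref{eq:enlarged}. Both bounds are $r$ times a constant that depends only on~$H$.
\end{proof}

\section{Meshes}\label{sec:meshes}

To prove Lemma~\ref{lem:narrow}, we join many far-apart vertices to all the hubs by short paths. This section studies the resulting configuration.

For $k\geq2$, a \emph{$(k,m,\Lambda)$-mesh} in~$G$ consists of connected sets $R_1,\dots,R_k$, the \emph{rows}, and connected sets $C_1,\dots,C_k$, the \emph{columns}, such that
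\begin{itemize}
\item any two rows are at distance more than~$10\Lambda$, and so are any two columns,
\item every row meets every column, and
\item $C_1\cup\dots\cup C_k$ is the union of at most $m$ paths of length at most~$\Lambda$.
\end{itemize}
A \emph{line} is a row or a column. A row may approach a column many times, so a mesh need not be a fat model of a grid. The last condition bounds the number of places that need attention. We separate these places with a standard pigeonhole argument.

\begin{lemma}\label{lem:gap}
Let $X\subseteq V(G)$ be a non-empty set with at most $m$ components. For every~$\delta$ there is an integer~$t$ with $0\leq t\leq(m-1)\delta$ such that any two components of $N^t[X]$ are at distance more than~$2\delta$.
\end{lemma}

\begin{proof}
Let $n_i$ be the number of components of $N^{i\delta}[X]$. Each component of $N^{(i+1)\delta}[X]$ contains a component of $N^{i\delta}[X]$, so $m\geq n_0\geq n_1\geq\dots\geq1$. Hence $n_i=n_{i+1}$ for some $i$ with $0\leq i\leq m-1$. Two components of $N^{i\delta}[X]$ at distance at most~$2\delta$ would lie in one component of $N^{(i+1)\delta}[X]$, so we can take $t=i\delta$.
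\end{proof}

\begin{lemma}\label{lem:bipartite}
Let $U_1,\dots,U_p$ and $Y_1,\dots,Y_q$ be connected sets. Suppose that any two of the sets~$U_a$ are at distance at least~$3K$, that the same holds for the sets~$Y_b$, and that $d(U_a,Y_b)\geq K$ for all $a$ and~$b$. Let $\Gamma$ be the bipartite graph on $u_1,\dots,u_p,y_1,\dots,y_q$ in which $u_ay_b$ is an edge exactly when $d(U_a,Y_b)=K$. Then $\Gamma$ is a $K$-fat minor of~$G$.
\end{lemma}

\begin{proof}
Use the given sets as branch sets, and represent the edge $u_ay_b$ by a shortest path between $U_a$ and~$Y_b$. This path lies in $N^K[U_a]\cap N^K[Y_b]$, so it is at distance at least~$2K$ from all other branch sets. Two distinct edges differ in~$a$ or in~$b$, so their paths are at distance at least $3K-2K=K$.
\end{proof}

\begin{lemma}\label{lem:mesh}
Suppose that $G$ has a $(k,m,\Lambda)$-mesh with $\Lambda\geq10m^2K$. Then $G$ has a finite $K$-fat minor~$\Gamma$ that contains pairwise disjoint connected sets $P_1,\dots,P_k$ and pairwise disjoint connected sets $Q_1,\dots,Q_k$ with $P_j\cap Q_i\neq\emptyset$ for all $i,j\in[k]$.
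\end{lemma}

\begin{proof}
Among the at most $m$ paths that make up the columns, consider those at distance at most~$\Lambda$ from some row, and let $Z$ be their union. Then $Z$ has at most $m$ components, and each of its vertices is within distance~$2\Lambda$ of a row. Moreover,
\begin{equation}\label{eq:outside}
\text{every vertex of a column outside $Z$ is at distance more than $\Lambda$ from all rows.}
\end{equation}
In particular, $Z$ contains every set $R_j\cap C_i$.

By Lemma~\ref{lem:gap} with $\delta=7mK$, there is a radius $t\leq7m(m-1)K$ such that the components $Z_1,\dots,Z_p$ of $N^t[Z]$ are pairwise at distance more than~$14mK$. Note that $p\leq m$. Let $T=5mK$, and call the sets $W_a=N^T[Z_a]$ \emph{knots}. The knots are connected, they cover~$Z$, and any two of them are at distance more than $4mK\geq4K$.

\begin{claim}\label{clm:knots}
Every knot meets at most one row and at most one column.
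\end{claim}

\begin{subproof}
Since $t+T\leq7m^2K\leq\Lambda$, every knot lies in $N^\Lambda[Z]$, and hence in the union of the sets $N^{3\Lambda}[R_j]$. These sets are pairwise at distance more than~$1$, so a knot meets only one of them. The same argument applies to the sets $N^\Lambda[C_i]$.
\end{subproof}

For a line~$L$, let $I_L=\{a\in[p]:W_a\cap L\neq\emptyset\}$. Consider a path in $G[L]$ that has its ends in distinct knots $W_a$ and~$W_{a'}$ and has no internal vertex in a knot. We call its interior a \emph{link of~$L$ joining $a$ and~$a'$}. A link is a connected set. It is at distance at least $T+1$ from each of $Z_1,\dots,Z_p$, with equality for $Z_a$ and~$Z_{a'}$.

Since $L$ is connected, the pairs joined by links of~$L$ form a connected graph on~$I_L$. Choose a spanning tree of this graph and one link for each of its edges. From now on, we consider only the chosen links. By Claim~\ref{clm:knots}, the sizes of the sets~$I_L$ sum to at most~$2m$, so there are at most $2m$ links in total. There is at least one, because a row meets different columns in different knots. Let $Y$ be the union of the links.

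By Lemma~\ref{lem:gap} with $\delta=2K$, there is a radius $\rho<4mK$ such that the components $Y_1,\dots,Y_q$ of $N^\rho[Y]$ are pairwise at distance more than~$4K$. Each of them contains a link.

\begin{claim}\label{clm:links}
For every $b\in[q]$, all links contained in~$Y_b$ belong to the same line.
\end{claim}

\begin{subproof}
Links of different lines are at distance more than~$\Lambda$. For two rows or two columns this holds by the definition of a mesh. For a row and a column it follows from~\eqref{eq:outside}, as links avoid~$Z$. Since $\Lambda>2\rho$, the sets obtained by applying $N^\rho[\,\cdot\,]$ to links of different lines are disjoint and have no edges between them.
\end{subproof}

Let $\tau=T+1-\rho-K$, so that $0\leq\tau\leq T$, and let $U_a=N^\tau[Z_a]\subseteq W_a$. For all $a$ and~$b$ we have
\[
d(U_a,Y_b)\geq T+1-\tau-\rho=K.
\]
Thus Lemma~\ref{lem:bipartite} applies. Let $\Gamma$ be the $K$-fat minor that it provides.

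Suppose that $Y_b$ contains a link joining $a$ and~$a'$. A shortest path from this link to~$Z_a$ has length $T+1$. After $\rho$ steps it is in~$Y_b$, and after $\rho+K$ steps it is in~$U_a$. Hence $y_b$ is adjacent in~$\Gamma$ to~$u_a$, and likewise to~$u_{a'}$.

For a line~$L$, let $\Gamma_L$ consist of the vertices~$u_a$ with $a\in I_L$ and the vertices~$y_b$ for which $Y_b$ contains a link of~$L$. By the previous paragraph and the choice of the links, $\Gamma_L$ is connected in~$\Gamma$. Set $P_j=\Gamma_{R_j}$ and $Q_i=\Gamma_{C_i}$. By Claims \ref{clm:knots} and~\ref{clm:links}, the sets~$P_j$ are pairwise disjoint, and so are the sets~$Q_i$. Finally, some knot~$W_a$ contains a vertex of $R_j\cap C_i$, and then $u_a\in P_j\cap Q_i$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:narrow}}\label{sec:mainlemma}

It remains to build a mesh from a set with many hubs, and to compare the graph from Lemma~\ref{lem:mesh} with Theorem~\ref{thm:grid}.

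\begin{proof}[Proof of Lemma~\ref{lem:narrow}]
Let $m=10k^2\lambda$ and $\Lambda=10m^2s$, and let $\sigma=10\Lambda=10^4k^4\lambda^2s$. Let $\sigma\leq D\leq\lambda\sigma$, and let $R_1,\dots,R_k$ be hubs of a set~$X$ with parameters $(\sigma,D)$. Suppose that $X$ cannot be covered by fewer than $k$ balls of radius~$3D$. Then we can greedily choose $x_1,\dots,x_k\in X$ that are pairwise at distance more than~$3D$.

For $i\in[k]$, let $C_i$ be the union of $k$ shortest paths, one from~$x_i$ to each hub. Then $C_i$ is connected, meets every hub, and lies within distance~$D$ of~$x_i$. So the sets~$C_i$ are pairwise at distance more than $D\geq10\Lambda$. Each of the $k^2$ paths has length at most $10\lambda\Lambda$, and hence is the union of at most $10\lambda$ paths of length at most~$\Lambda$. Thus the sets $R_j$ and~$C_i$ form a $(k,m,\Lambda)$-mesh. As $s\geq K$, Lemma~\ref{lem:mesh} applies. Let $\Gamma$, $P_j$, and~$Q_i$ be as in that lemma.

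Choose one vertex from each set $P_j\cap Q_i$, and let $W$ be the set of these $k^2=16t_H^2$ distinct vertices. Any set~$S$ of at most $t_H$ vertices of~$\Gamma$ avoids at least $3t_H$ of the sets~$P_j$ and at least $3t_H$ of the sets~$Q_i$. The union of the avoided sets is connected and contains at least $9t_H^2>|W|/2$ vertices of~$W$. So $S$ is not a balanced separator for~$W$. By Theorem~\ref{thm:grid}, $H$ is a minor of~$\Gamma$. By Observation~\ref{obs:minor}, $H$ is then a $K$-fat minor of~$G$, a contradiction.
\end{proof}

\end{document}
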